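\documentclass[a4paper,english,10pt,twoside,article]{memoir}
\usepackage{babel}
\usepackage{amsmath,amssymb}
\usepackage{mathtools}
\usepackage[thmmarks]{ntheorem}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator*{\colim}{colim}
\DeclarePairedDelimiter\absv{\lvert}{\rvert}

\newcommand{\Gl}{\mathrm{Gl}}
\newcommand{\Sl}{\mathrm{Sl}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}[1]{\mathcal{#1}}

\theoremsymbol{$\blacklozenge$}
\theorembodyfont{}
\newtheorem{definition}{Definition}[chapter]
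\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{const}[definition]{Construction}
\theoremsymbol{$\square$}
\newtheorem*{bevis}{Proof:}

\begin{document}

\pagestyle{plain}

\begin{center}
  {\LARGE Characters and Modular Invariance\\[1ex] of 2-vector Bundles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent \textbf{ABSTRACT}. In \cite{BDR} 2-vector bundles are proposed
as cocycles for a form of elliptic cohomology, so their amplitudes on
tori ought to be modular invariant. The usual proofs of modular
invariance need invertible transition functors, which 2-vector bundles
do not have. We prove it, at every prime $p$, for all 2-vector bundles
over the classifying space of a finite group, and we determine
rationally which amplitudes occur. For $p$-groups this computes the
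Grothendieck ring of $KU_p$-linear representations up to torsion and
nilpotents, a problem raised in \cite{CMNN}. More generally we prove
that characters of representations over a Lubin--Tate spectrum of any
height $n$ are invariant under $\Sl_{n+1}(\Z_p)$, and that they are
Hopkins--Kuhn--Ravenel characters of height $n+1$.

\chapter{Introduction}

In \cite{BDR} a 2-vector bundle is described by matrices of vector
bundles on the double intersections of an open cover. These are only
asked to be weakly invertible, meaning that the matrix of dimensions has
determinant $\pm1$. This weakening is what leads to the spectrum $K(ku)$
(see \cite{BDRR}), which has the chromatic complexity of elliptic
cohomology (see \cite{AR}). It also stands in the way of the other aim of
\cite{BDR}, which is to produce elliptic objects. A gerbe with
connection has a holonomy on closed surfaces (see \cite{Bry}). In
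\cite{Kr} connective structures are extended to 2-vector bundles, and an
oriented 2-vector bundle is given a determinant gerbe. However, this
does not give a surface holonomy for the bundle itself.

For tori there is a candidate. A 2-vector bundle on $X$ determines a
bundle of $ku$-modules, and the trace of its monodromy is a class in the
K-theory of the free loop space $LX$. Let $X=BG$ for a finite group $G$.
The components of $LX$ are classifying spaces of centralizers $Z(h)$,
and by \cite{At} the trace is a completed virtual representation of each
of these. Evaluating its character at $g\in Z(h)$ gives a number
$\chi(g,h)$ for each pair of commuting elements of $p$-power order. This
is the amplitude of the torus $T^2\to BG$ with holonomies $g$ and $h$.
The two circles play quite different parts in its definition: $h$ acts
on a module, whereas $g$ is a point at which a cohomology class is
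evaluated. Modular invariance is the statement that nevertheless
\begin{align} \label{modular}
  \chi(g^ah^c,g^bh^d)=\chi(g,h) \qquad\text{for all}\quad
  \begin{bmatrix} a&b\\ c&d \end{bmatrix}\in \Sl_2(\Z).
\end{align}

For an action of $G$ on a 2-vector space by equivalences, $\chi$ is the
2-character of \cite{GK} and \cite{Bar}, and \eqref{modular} can be read
off from a formula. General theorems on commuting two traces are proven
in \cite{BN} and \cite{CP}. They need 2-dualizable objects, and do not
apply to $ku$-modules. The ring in which the representations of interest
live is
\begin{align*}
  \Rep(G,E)=K_0\bigl(\Fun(BG,\Perf(E))\bigr),
\end{align*}
with $E$ a form of K-theory. These representations are studied in
\cite{Tr}, \cite{Mal} and \cite{CMNN}. The last paper asks for the
calculation of $\Rep(G,KU)$ and proves an induction theorem for it. It
also predicts that a class should be determined by a 2-character, and
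that this should generalize to higher heights.

In section 2 we construct the character for $E=KU_p$, and for
Lubin--Tate spectra of any height $n$. It is a function of $n+1$
commuting elements of $p$-power order, that is, of a homomorphism
$\alpha\colon\Z_p^{n+1}\to G$.

In section 3 we prove the main result, theorem \ref{main}. For every
$n$, $p$ and $G$ the values of the character are cyclotomic integers,
and
\begin{align} \label{equiv}
  \chi_{\alpha\gamma}=\sigma_{\det\gamma}\circ\chi_\alpha
  \qquad\text{for all}\quad \gamma\in\Gl_{n+1}(\Z_p),
\end{align}
where $\sigma_d$ raises $p$-power roots of unity to the power $d$. For
$n=1$ this contains \eqref{modular}. We also prove that $\chi$ is the
character, in the sense of \cite{HKR}, of a class in a Lubin--Tate
theory of height $n+1$. For 2-vector spaces this is the analogy that
motivated \cite{GK}. Conversely, every class function satisfying
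\eqref{equiv} is a rational combination of characters. The idea of the
proof is to compute the rank of the homotopy fixed points of a
representation twice, once at height $n$ and once at height $n+1$, and
to compare the two answers using linear independence of characters.

In section 4 we assume that $G$ is a $p$-group and that $n=1$ or $p=2$.
We show that the character identifies $\Rep(G,E)\otimes\Q$, modulo its
nilradical, with the ring of class functions satisfying \eqref{equiv}.
This follows from a formula for all the rational K-groups,
\begin{align*}
  K_*\bigl(\Fun(BG,\Perf(E))\bigr)\otimes\Q\cong
  \Map_{\Gl_{n+1}(\Z_p)}\bigl(\Hom(\Z_p^{n+1},G)/G,\,V_*\bigr),
\end{align*}
in which the ring $V_*$ does not depend on $G$. We do not prove that the
nilradical vanishes, and we do not treat classes in $K(ku)^0(BG)$ which
are not differences of bundles of finite rank.

\chapter{Construction of the Character}

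We fix a prime $p$. Throughout, $E$ is either the $p$-completion $KU_p$,
in which case $n=1$, or a Lubin--Tate spectrum of height $n\geq1$ with
residue field $\overline{\F}_p$. Categories are $\infty$-categories, and
$G$ is a finite group. We put
\begin{align*}
  \Lambda=\Z_p^{n+1},\qquad A_k=\Lambda/p^k\Lambda,\qquad
  \Gamma=\Gl_{n+1}(\Z_p).
\end{align*}

\begin{definition}
  Let $\mc{C}_G=\Fun(BG,\Perf(E))$ be the symmetric monoidal category of
  perfect $E$-modules with an action of $G$. We call its objects
  \textbf{representations}, and write $\Rep(G)=K_0(\mc{C}_G)$.
\end{definition}

Since $\pi_0E$ is regular and local, every perfect $E$-module is built
from finitely many shifts of $E$. So the rank, by which we mean the even
rank minus the odd rank, is an isomorphism $\rk\colon K_0(E)\to\Z$.

\begin{const} \label{bundles}
  Let $\mc{V}$ be the bipermutative category of complex vector spaces.
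  By \cite{BDR} a charted 2-vector bundle of rank $r$ over $BG$ has a
  classifying map to $\absv{B\Gl_r(\mc{V})}$. We compose this with
  \begin{align*}
    \absv{B\Gl_r(\mc{V})}\to B\Gl_r(ku)\to B\Gl_r(KU_p),
  \end{align*}
  where the first map is the group completion of \cite{BDRR}. The result
  is a representation of $G$ on a free $KU_p$-module of rank $r$.
\end{const}

\begin{lemma} \label{push}
  For a homomorphism $f\colon H\to G$ of finite groups, the restriction
  $f^*\colon\mc{C}_G\to\mc{C}_H$ has a right adjoint $f_*$. It satisfies
  the projection formula, and base change for homotopy pullbacks of
  classifying spaces.
\end{lemma}

\begin{bevis}
  Right Kan extension of $E$-modules has these properties, the first
  because representations are dualizable. So we only have to see that it
  preserves perfect modules. The underlying module of $f_*M$ is a finite
  sum of copies of $M^{h\ker f}$, so we may assume $G=1$. In
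  $K(n)$-local $E$-modules homotopy orbits and fixed points for $H$
  agree (see \cite{HL}). For any such module $Y$ this gives
  \begin{align*}
    \hom(M_{hH},Y)\simeq(M^\vee\otimes Y)^{hH}\simeq
    (M^\vee)_{hH}\otimes Y.
  \end{align*}
  So $M^{hH}\simeq M_{hH}$ is dualizable, and dualizable $K(n)$-local
  $E$-modules are perfect by \cite{Mat}.
\end{bevis}

For an inclusion we also write $\Ind_H^G$ for $f_*$.

\begin{definition} \label{integral}
  For a $T(m)$-local spectrum $Y$ the norm map from the $T(m)$-local
  homotopy orbits $Y_{hG}$ to $Y^{BG}$ is an equivalence by \cite{Ku}.
  Its inverse followed by the projection $Y_{hG}\to Y$ defines the
  \textbf{integral}
  \begin{align*}
    \textstyle\int_G\colon Y^0(BG)\to\pi_0Y,
  \end{align*}
  which is natural in $Y$. In the same way one integrates along any map
  of finite groupoids. This is compatible with composition, and for a
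  finite covering it is the transfer (see \cite{HL}).
\end{definition}

We will use the following facts at the two heights $n$ and $n+1$.

\begin{lemma} \label{hkr}
  Let $F$ be a Lubin--Tate spectrum of height $m$. There is an
  $F^0$-algebra $L_F$, which is an integral domain containing $\Q$, with
  an action $\gamma\mapsto\gamma^*$ of $\Gl_m(\Z_p)$. For each
  $\beta\colon\Z_p^m\to G$ there is an $F^0$-algebra homomorphism
  $\ev_\beta\colon F^0(BG)\to L_F$, and the following holds.
  \begin{enumerate}[1)]
  \item The $\ev_\beta$ are natural in $G$ and satisfy
    $\ev_{\beta\gamma}=\gamma^*\ev_\beta$. They identify
    $L_F\otimes_{F^0}F^0(BG)$ with the conjugation invariant functions
    $\Hom(\Z_p^m,G)\to L_F$.
  \item The transfer from a subgroup corresponds to induction of class
    functions.
  \item For an abelian $p$-group $A$ we have
    $\int_A=\absv{A}^{-1}\sum_\beta\ev_\beta$.
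  \item If the residue field of $F$ is algebraically closed, then every
    element of $L_F$ which is algebraic over $\Q$ is fixed by
    $\Sl_m(\Z_p)$.
  \end{enumerate}
\end{lemma}

\begin{bevis}
  Parts 1) and 2) are proven in \cite{HKR}, with
  $L_F=\colim_kD_k[1/p]$. Here $D_k$ is the ring classifying level $p^k$
  structures on the formal group of $F$. It is a regular local ring by
  \cite{Dr}, and so a domain.

  Part 3) goes back to \cite{St}, and we recall the argument. The
  integral is $F^0$-linear, so by 1) it equals
  $\sum_\beta c_\beta\ev_\beta$ for some $c_\beta\in L_F$. Let
  $\delta\in F^0(BA)\otimes_{F^0}F^0(BA)$ be the transfer of $1$ along
  the diagonal. Integrating out the first variable of $\delta$ gives
  $1$, since the diagonal is a section of the projection. By 2) the
  value of $\delta$ at $(\beta,\beta')$ is $\absv{A}$ if $\beta=\beta'$
  and $0$ otherwise. Hence $c_\beta\absv{A}=1$.

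  For part 4) we use the theorem of \cite{Str}: the group
  $\Gl_m(\Z/p^k)$ acts on the geometrically connected components of the
  rigid generic fibre of $\operatorname{Spf}D_k$ through the
  determinant. This is proven for the residue field $\overline{\F}_p$,
  and the general case follows by base change. An algebraic element of
  $D_k[1/p]$ is a locally constant function on the geometric generic
  fibre. So it is fixed by any matrix preserving each component.
\end{bevis}

\begin{const} \label{character}
  Let $M\in\mc{C}_G$. An element $h\in G$ acts as an automorphism of the
  restriction of $M$ to the centralizer $Z(h)$. Since this restriction
  is dualizable, the automorphism has a trace
  \begin{align*}
    \tr(h\mid M)\in E^0(BZ(h)).
  \end{align*}
  Together these classes form the trace of monodromy
  $\tr M\in E^0(LBG)$. Traces are multiplicative, and they are additive
  in cofibre sequences (see e.g. \cite{HSS}).

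  A homomorphism $\alpha\colon\Lambda\to G$ is a tuple
  $(g_1,\dots,g_n,h)$ of commuting elements of $p$-power order. We define
  the \textbf{character} by
  \begin{align*}
    \chi_\alpha(M)=\ev_{(g_1,\dots,g_n)}\tr(h\mid M)\in L_E.
  \end{align*}
  Each $\chi_\alpha$ is a ring homomorphism $\Rep(G)\otimes\Q\to L_E$.
  It only depends on the conjugacy class of $\alpha$, and we have
  $\chi_\alpha(f^*M)=\chi_{f\alpha}(M)$ for any homomorphism $f$. For
  $E=KU_p$ the map $\ev_g$ is evaluation of the usual character at $g$,
  so we recover the amplitudes in the introduction.
\end{const}

\begin{lemma} \label{induced}
  For $H\leq G$ and $N\in\mc{C}_H$ we have
  \begin{align*}
    \chi_\alpha(\Ind_H^GN)=\sum_{gH\in(G/H)^{\alpha(\Lambda)}}
    \chi_{g^{-1}\alpha g}(N).
  \end{align*}
  For an abelian $p$-group $A$ and $M\in\mc{C}_A$ we have
  \begin{align*}
    \rk(M^{hA})=\frac{1}{\absv{A}}\sum_{\alpha\colon\Lambda\to A}
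    \chi_\alpha(M).
  \end{align*}
\end{lemma}

\begin{bevis}
  We apply the induced character formula of \cite{CCRY} to $K(n)$-local
  $E$-modules. It says that for $f\colon H\to G$ the class $\tr(f_*N)$
  is the integral of $\tr N$ along $LBH\to LBG$. For an inclusion this
  map is a finite covering, and the first formula follows from lemma
  \ref{hkr} 2). For $A\to1$ we have $LBA\simeq A\times BA$, and the
  trace of the identity of a perfect module is its rank. So
  $\rk(M^{hA})=\sum_h\int_A\tr(h\mid M)$, and we use lemma \ref{hkr} 3).
\end{bevis}

\begin{definition}
  The rational Burnside ring of $G$ maps to $\Rep(G)\otimes\Q$ by
  $[G/H]\mapsto\Ind_H^GE$. Let $e_G$ be the image of the idempotent which
  has one $G$-fixed point and no $H$-fixed points for $H\neq G$. It
  restricts to zero on proper subgroups, and so it annihilates all
  classes induced from these. By lemma \ref{induced} we have
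  $\chi_\alpha(e_G)=1$ if $\alpha$ is surjective, and
  $\chi_\alpha(e_G)=0$ otherwise.
\end{definition}

We need one family of examples. For $n=1$ these are the gerbes defined by
the Heisenberg groups.

\begin{lemma} \label{heis}
  For each $k\geq1$ there is an invertible object
  $\tau\in\mc{C}_{A_k}$ and a primitive $p^k$-th root of unity
  $\zeta\in L_E$ such that $\chi_\alpha(\tau)=\zeta^{\det\alpha}$. Here
  $\alpha\colon\Lambda\to A_k$ is viewed as a square matrix over
  $\Z/p^k$.
\end{lemma}

\begin{bevis}
  There is an infinite loop map
  $\omega\colon K(\Z/p^k,n)\to\Gl_1(E)$ whose class generates
  $E^0(K(\Z/p^k,n))$ as an $E^0$-algebra. For $KU_p$ it is given by the
  standard character of $\Z/p^k$, and in general by the Fourier transform
  of \cite{HL} and \cite{BCSY}. By \cite{Lu} the evaluations in lemma
  \ref{hkr} extend naturally to spaces $X$ with finitely many non-zero
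  homotopy groups, all finite $p$-groups. They identify
  $L_E\otimes_{E^0}E^0(X)$ with the functions on $[T^n,X]$. So $\omega$
  becomes an injective function on $[T^n,K(\Z/p^k,n)]=\Z/p^k$. It is a
  homomorphism because $\omega$ is an H-map. Hence it is
  $j\mapsto\zeta^j$ with $\zeta$ primitive.

  Delooping $\omega$ gives a bundle of invertible modules on
  $X=K(\Z/p^k,n+1)$. Its trace is a class on $LX$ which restricts to
  $\omega$ on $\Omega X$. Since $[T^n,\Omega X]\to[T^n,LX]$ is a
  bijection, the value of the trace on a class in
  $H^{n+1}(T^{n+1};\Z/p^k)=\Z/p^k$ is $\zeta$ raised to that class, for
  a suitable orientation of the torus. Let $\tau$ be the pullback along
  the map $BA_k\to X$ given by the cup product of the $n+1$ coordinates
  in $H^1(BA_k;\Z/p^k)$. The pullback of this cup product along $\alpha$
  is $\det\alpha$.
\end{bevis}

\chapter{Modular Invariance}

So far the group $\Gamma$ has no reason to act on the values of $\chi$,
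since $L_E$ only carries an action of $\Gl_n(\Z_p)$. We therefore define
a second character one height up, where the symmetry is built in.

\begin{const} \label{second}
  By \cite[Theorem A]{Yu} the commutative ring spectrum
  $\mc{K}=L_{T(n+1)}K(E)$ is non-zero. By the Nullstellensatz of
  \cite{BSY} it therefore admits an $E_\infty$-map to a Lubin--Tate
  spectrum $F$ of height $n+1$ with algebraically closed residue field.
  We fix such a map.

  A representation defines a map $BG\to\Omega^\infty K(E)$. This is the
  coassembly map, and it gives natural ring homomorphisms
  \begin{align*}
    c\colon\Rep(G)\to K(E)^0(BG)\to\mc{K}^0(BG)\to F^0(BG).
  \end{align*}
  For $\alpha\colon\Lambda\to G$ we put $\chi^F_\alpha=\ev_\alpha\circ c$,
  and extend this to $\Rep(G)\otimes\Q$. By lemma \ref{hkr} 1) we have
  $\chi^F_{\alpha\gamma}=\gamma^*\chi^F_\alpha$ for $\gamma\in\Gamma$.
\end{const}

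The next lemma is an instance of the higher semiadditivity of K-theory
(see \cite{BMS} and \cite{BMCSY}). We include the short proof of the case
we need.

\begin{lemma} \label{rankF}
  For an abelian $p$-group $A$ and $M\in\mc{C}_A$ we have
  \begin{align*}
    \rk(M^{hA})=\frac{1}{\absv{A}}\sum_{\alpha\colon\Lambda\to A}
    \chi^F_\alpha(M).
  \end{align*}
\end{lemma}

\begin{bevis}
  Assembly for the group ring $E[A]$, the inclusion
  $\Perf(E[A])\subset\mc{C}_A$ and coassembly give maps of
  $T(n+1)$-local spectra
  \begin{align*}
    \mc{K}_{hA}\xrightarrow{\ a\ }L_{T(n+1)}K(\mc{C}_A)
    \xrightarrow{\ b\ }\mc{K}^{BA}.
  \end{align*}
  By \cite[Theorem 1.2]{Mal} the composite is the norm map, which is an
  equivalence. By \cite[Theorem C]{CMNN} the map $b$ is an equivalence;
  that theorem applies to any action of a finite $p$-group on an
  $L_n^f$-local category, such as $\Perf(E)$. So $a$ is an equivalence.

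  Let $s\colon L_{T(n+1)}K(\mc{C}_A)\to\mc{K}$ be induced by
  $M\mapsto M^{hA}$. On $\Perf(E[A])$ the norm identifies this functor
  with base change along $E[A]\to E$. By naturality of assembly, $sa$ is
  therefore the projection $\mc{K}_{hA}\to\mc{K}$. This shows that
  $s=\int_A\circ\, b$. Since the integral is natural for $\mc{K}\to F$,
  we get $\int_Ac(M)=\rk(M^{hA})$ in $\pi_0F$. Now use lemma
  \ref{hkr} 3).
\end{bevis}

By lemma \ref{heis} the ring $L_E$ contains the field
$\Q(\mu_{p^\infty})$. For $d\in\Z_p^\times$ we let $\sigma_d$ be the
automorphism of this field raising $p$-power roots of unity to the
power $d$.

\begin{theorem} \label{main}
  Let $G$ be a finite group, $x\in\Rep(G)$ and
  $\alpha\colon\Lambda\to G$.
  \begin{enumerate}[1)]
  \item The value $\chi_\alpha(x)$ lies in $\Z[\mu_{p^\infty}]$.
  \item For all $\gamma\in\Gamma$ we have
    $\chi_{\alpha\gamma}(x)=\sigma_{\det\gamma}\,\chi_\alpha(x)$. In
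    particular the character is invariant under $\Sl_{n+1}(\Z_p)$.
  \item There is an embedding $\iota\colon\Q(\mu_{p^\infty})\to L_F$,
    independent of $G$, $x$ and $\alpha$, such that
    $\chi^F_\alpha(x)=\iota\,\chi_\alpha(x)$.
  \end{enumerate}
\end{theorem}

\begin{bevis}
  Every $\alpha$ factors through $A=A_k$ for large $k$. So by naturality
  we may assume that $G=A$ and that $\alpha$ is surjective. We identify
  $\Hom(\Lambda,A)$ with the square matrices over $\Z/p^k$. The
  surjections are then the invertible matrices, and the quotient map is
  the matrix $1$. Choose an algebraically closed field $\Omega$
  containing both $L_E$ and $L_F$. Lemmas \ref{induced} and \ref{rankF}
  show that for all $x\in\Rep(A)$
  \begin{align} \label{twice}
    \sum_\alpha\chi_\alpha(x)=\sum_\alpha\chi^F_\alpha(x),
  \end{align}
  where the sums are over all matrices, and that both sides are
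  integers.

  First we show that all values $\chi_\alpha(x)$ are algebraic integers.
  The power sums $s_j=\sum_\alpha\chi_\alpha(x)^j$ are integers, by
  \eqref{twice} for $x^j$. By Newton's identities the values are thus
  algebraic. Furthermore, the series
  \begin{align*}
    \sum_{j\geq0}s_jT^j=\sum_\alpha\frac{1}{1-\chi_\alpha(x)T}
  \end{align*}
  converges on the open unit disc for every non-archimedean absolute
  value. So the right hand side has no pole there, and no value has
  absolute value greater than $1$.

  Distinct ring homomorphisms to a field are linearly independent. Since
  $\Omega$ has characteristic zero, \eqref{twice} implies that the two
  families $(\chi_\alpha)$ and $(\chi^F_\alpha)$ of homomorphisms
  $\Rep(A)\to\Omega$ agree up to reordering. So let $\alpha$ be
  invertible, and write $\chi_\alpha=\chi^F_{\alpha'}$. This
  homomorphism sends $e_A$ to $1$. If $\alpha'$ were not surjective,
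  $\chi^F_{\alpha'}$ would factor through restriction to a proper
  subgroup and would send $e_A$ to $0$. So $\alpha'$ is invertible.

  The values of each $\chi^F_{\alpha'}$ are algebraic. By lemma
  \ref{hkr} 4) we get
  \begin{align*}
    \chi^F_{\alpha'\gamma}=\gamma^*\chi^F_{\alpha'}=\chi^F_{\alpha'}
    \qquad\text{for}\quad\gamma\in\Sl_{n+1}(\Z_p).
  \end{align*}
  Hence there are at most $\absv{(\Z/p^k)^\times}$ distinct homomorphisms
  among the $\chi^F_{\alpha'}$ with $\alpha'$ invertible, and so also
  among the $\chi_\alpha$ with $\alpha$ invertible. On the other hand
  $\chi_\alpha(\tau)=\zeta^{\det\alpha}$ by lemma \ref{heis}, and this
  already takes that many values. We conclude that for invertible
  $\alpha$ the homomorphism $\chi_\alpha$ only depends on $\det\alpha$.

  Let $\sigma$ be an automorphism of $\Omega$, say with
  $\sigma\zeta=\zeta^d$. It fixes the sum in \eqref{twice}, so by linear
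  independence again $\sigma\chi_1=\chi_\alpha$ for some $\alpha$.
  Evaluating on $e_A$ shows that $\alpha$ is invertible, and evaluating
  on $\tau$ shows that $\det\alpha=d$. If $d=1$ this gives
  $\sigma\chi_1=\chi_1$, so $\chi_1$ takes values in $\Q(\zeta)$. For
  general $d$ it gives $\chi_\alpha=\sigma_{\det\alpha}\chi_1$ for all
  invertible $\alpha$. This proves 1) and 2).

  Finally, $\chi_1=\chi^F_{\alpha'}$ with $\alpha'$ invertible, and
  $\chi^F_1$ is obtained from $\chi^F_{\alpha'}$ by applying an
  automorphism of $L_F$. So $\chi^F_1=\iota_k\chi_1$ for an embedding
  $\iota_k\colon\Q(\mu_{p^k})\to L_F$. It is unique, because $\chi_1$
  maps $\Rep(A)\otimes\Q$ onto this field. Pulling back along
  $A_{k+1}\to A_k$ shows that $\iota_{k+1}$ extends $\iota_k$. The
  $\iota_k$ thus assemble to $\iota$, and 3) follows by naturality.
\end{bevis}

\begin{definition}
  Let $\Cl(G)$ be the $\Q$-algebra of conjugation invariant functions
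  $\phi\colon\Hom(\Lambda,G)\to\Q(\mu_{p^\infty})$ such that
  $\phi(\alpha\gamma)=\sigma_{\det\gamma}\phi(\alpha)$ for all
  $\gamma\in\Gamma$. We call these the \textbf{modular class functions}.
\end{definition}

\begin{theorem} \label{onto}
  The character is a surjective ring homomorphism
  \begin{align*}
    \chi\colon\Rep(G)\otimes\Q\to\Cl(G).
  \end{align*}
\end{theorem}

\begin{bevis}
  It lands in $\Cl(G)$ by theorem \ref{main}. Let $B$ be a quotient of
  $\Lambda$. Write it as $\bigoplus_{i=0}^n\Z/p^{a_i}$, where we allow
  $a_i=0$, and let $a$ be the least of the $a_i$. The surjections
  $\Lambda\to B$ form a single $\Gamma$-orbit. The determinants of the
  elements stabilizing one of them are precisely the units congruent to
  $1$ modulo $p^a$. So a function in $\Cl(B)$ supported on the
  surjections is determined by one value, which lies in $\Q(\mu_{p^a})$.
  Let $\tau_B$ be the pullback of $\tau$ along $B\to B/p^aB\cong A_a$,
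  with $\tau_B=1$ if $a=0$. Then the characters of the classes
  $e_B\tau_B^j$ span all such functions.

  Now let $\phi\in\Cl(G)$. For each subgroup $B\leq G$ which is a
  quotient of $\Lambda$, choose $x_B\in\Rep(B)\otimes\Q$ whose character
  equals $\phi$ on the surjections and vanishes elsewhere. By lemma
  \ref{induced} the class
  \begin{align*}
    \sum_{(B)}\frac{1}{\absv{N_G(B):B}}\Ind_B^Gx_B,
  \end{align*}
  with the sum over conjugacy classes, has character $\phi$.
\end{bevis}

\begin{corollary}
  The torus amplitudes of any charted 2-vector bundle over $BG$ are
  cyclotomic integers and satisfy \eqref{modular}. They only depend on
  the class of the bundle in $K(ku)^0(BG)$. Moreover, they agree with the
  amplitudes of a rational combination of gerbes pushed forward along
  finite coverings of $BG$.
\end{corollary}

\begin{bevis}
  Apply theorem \ref{main} to the representation in construction
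  \ref{bundles}. Its image in $F^0(BG)$ is the image of the class in
  $K(ku)^0(BG)$, so the second statement follows from part 3). The last
  statement holds because the proof of theorem \ref{onto} only uses
  rational combinations of representations induced from gerbes.
\end{bevis}

\chapter{Level Structures}

It remains to see how much the character forgets. In this section all
groups are finite $p$-groups, and we assume that $n=1$ or $p=2$. This is
only used through \cite[Theorem E]{CMNN}, which says that in these cases
the unit of $\Rep(H)\otimes\Q$ is a sum of classes induced from abelian
subgroups of rank at most $n+1$. Consequently
\begin{align} \label{swan}
  e_H=0\qquad\text{unless $H$ is a quotient of $\Lambda$.}
\end{align}
The results below hold for any $n$ and $p$ for which \eqref{swan} does.

\begin{const}
  Let $\Phi^H_*=e_H\cdot(K_*(\mc{C}_H)\otimes\Q)$. This is a graded ring
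  with unit $e_H$. The groups $K_*(\mc{C}_H)\otimes\Q$ form a rational
  Mackey functor. So by the usual splitting of these (see
  \cite[Appendix A]{GM}) the maps $x\mapsto e_H\res_Hx$ give an
  isomorphism
  \begin{align} \label{split}
    K_*(\mc{C}_G)\otimes\Q\cong\prod_{(H)}(\Phi^H_*)^{N_G(H)},
  \end{align}
  with the product over conjugacy classes of subgroups.

  For a surjection $q\colon A\to B$ we have $e_A\,q^*e_B=e_A$. So
  $y\mapsto e_A\,q^*y$ is a ring homomorphism $\Phi^B_*\to\Phi^A_*$, and
  these are compatible with composition. We define
  \begin{align*}
    V_*=\colim_k\Phi^{A_k}_*,
  \end{align*}
  on which $\Gamma$ acts through the finite quotients
  $\Gl_{n+1}(\Z/p^k)$. For $\alpha\colon\Lambda\to G$ choose a
  factorization $\bar\alpha\colon A_k\to G$, and put
  \begin{align*}
    \hat\chi_\alpha(x)=e_{A_k}\,\bar\alpha^*x\in V_*
    \qquad\text{for}\quad x\in K_*(\mc{C}_G)\otimes\Q.
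  \end{align*}
  This does not depend on $k$, and
  $\hat\chi_{\alpha\gamma}=\gamma^*\hat\chi_\alpha$.
\end{const}

The following lemma says that the rings $\Phi^{A_k}_*$ behave like
functions on a tower of level structures.

\begin{lemma} \label{galois}
  Let $q\colon A=A_k\to B$ be surjective, and let $S$ be the group of
  automorphisms $\gamma$ of $A$ with $q\gamma=q$. Then
  $y\mapsto e_A\,q^*y$ is an isomorphism $\Phi^B_*\to(\Phi^A_*)^S$.
\end{lemma}

\begin{bevis}
  Write $e=e_A$, and let $P=A\times_BA$ with projections $p_1$ and
  $p_2$. Since $q$ is surjective, $BP$ is the homotopy pullback. So
  $q^*q_*=p_{2*}p_1^*$ by lemma \ref{push}.

  Counting fixed points in the Burnside ring of the abelian group $P$
  gives
  \begin{align*}
    p_1^*e\cdot p_2^*e=\sum_H\frac{1}{\absv{P:H}}\Ind_H^Pe_H,
  \end{align*}
  where $H$ runs through the subgroups mapping onto $A$ under both
  projections. By \eqref{swan} only those generated by $n+1$ elements
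  contribute. Such an $H$ is killed by $p^k$, so it has order at most
  $\absv{A}$. It is therefore the image of
  $i_\gamma=(\gamma,1)\colon A\to P$ for a unique $\gamma\in S$, and its
  index is $\absv{\ker q}$. For $x\in\Phi^A_*$ the projection formula now
  gives
  \begin{align} \label{trace}
    e\,q^*q_*x=p_{2*}(p_1^*x\cdot p_1^*e\cdot p_2^*e)
    =\frac{1}{\absv{\ker q}}\sum_{\gamma\in S}
    p_{2*}(p_1^*x\cdot i_{\gamma*}e)
    =\frac{1}{\absv{\ker q}}\sum_{\gamma\in S}\gamma^*x.
  \end{align}
  So an $S$-invariant $x$ is a rational multiple of $e\,q^*(e_B\,q_*x)$,
  which proves surjectivity.

  For injectivity we claim that $e_B\,q_*e=\lambda e_B$ with
  $\lambda\in\Q$. The class $e$ is a rational combination of the
  $\Ind_H^AE$, and $q_*\Ind_H^AE=(q|_H)_*E$. If $q(H)\neq B$ this is
  induced from a proper subgroup and is killed by $e_B$. If $q(H)=B$ its
  underlying module is $E^{BN}$ with $N=H\cap\ker q$, and its homotopy
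  fixed points are $E^{BH}$. As the groups are abelian, $E^*(BN)$ is
  finite free and even, and $E^0(BH)\to E^0(BN)$ is surjective (see
  \cite{HKR}). Lifting a basis identifies $(q|_H)_*E$ with a sum of
  copies of the trivial representation. This proves the claim.

  Equation \eqref{trace} for $x=e$ gives
  $\lambda e=(\absv{S}/\absv{\ker q})\,e$. Since $e$ has non-zero
  character, $\lambda\neq0$. If $y\in\Phi^B_*$ and $e\,q^*y=0$, then
  $\lambda y=y\cdot q_*e=q_*(e\,q^*y)=0$, so $y=0$.
\end{bevis}

\begin{theorem} \label{structure}
  Let $G$ be a finite $p$-group, and assume that $n=1$ or $p=2$.
  \begin{enumerate}[1)]
  \item The map $\hat\chi$ is an isomorphism of graded rings
    \begin{align*}
      K_*(\mc{C}_G)\otimes\Q\cong
      \Map_\Gamma\bigl(\Hom(\Lambda,G)/G,\,V_*\bigr).
    \end{align*}
    In particular $V_*^\Gamma=K_*(E)\otimes\Q$.
  \item The quotient of $V_0$ by its nilradical is $\Q(\mu_{p^\infty})$,
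    on which $\Gamma$ acts through the determinant.
  \item The character induces an isomorphism
    \begin{align*}
      (\Rep(G)\otimes\Q)/\text{nilradical}\cong\Cl(G).
    \end{align*}
  \end{enumerate}
\end{theorem}

\begin{bevis}
  The orbits of $\Gamma$ on $\Hom(\Lambda,G)/G$ correspond, by taking
  images, to the conjugacy classes of subgroups $B$ which are quotients
  of $\Lambda$. By \eqref{swan} these index the factors which contribute
  to \eqref{split}. Let $\alpha$ have image $B$. An equivariant function
  on its orbit is the same as an element of $V_*$ fixed by all $\gamma$
  for which $\alpha\gamma$ is conjugate to $\alpha$. By lemma
  \ref{galois} the elements fixed by all $\gamma$ with
  $\alpha\gamma=\alpha$ form $\Phi^B_*$. Every automorphism of $B$ lifts
  to $\Gamma$, so the remaining condition is invariance under $N_G(B)$.
  Comparing with \eqref{split} proves 1).

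  The homomorphisms $\chi_1\colon\Phi^{A_k}_0\to\Q(\mu_{p^k})$ assemble
  to a surjection $V_0\to\Q(\mu_{p^\infty})$, which is equivariant by
  theorem \ref{main}. Let $x\in\Phi^{A_k}_0$ be in its kernel, and
  consider the polynomial
  \begin{align*}
    \prod_{\gamma\in\Gl_{n+1}(\Z/p^k)}(T-\gamma^*x).
  \end{align*}
  By lemma \ref{galois} for the trivial group $B$, its coefficients lie
  in $K_0(E)\otimes\Q=\Q$. So they may be computed after applying
  $\chi_1$. By equivariance $\chi_1(\gamma^*x)=0$ for all $\gamma$, so
  the polynomial is a power of $T$. As $x$ is a root, it is nilpotent.
  This proves 2).

  The character $\chi_\alpha$ is $\hat\chi_\alpha$ followed by
  $V_0\to\Q(\mu_{p^\infty})$. If $\chi(x)=0$, then the finitely many
  values of $\hat\chi(x)$ are nilpotent by 2), and $x$ is nilpotent by
  1). Since $\Cl(G)$ is reduced, 3) follows from theorem \ref{onto}.
\end{bevis}

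In the last two remarks $E=KU_p$ and $G=A_1=\Z/p\times\Z/p$, and $C$ runs
through the $p+1$ subgroups of order $p$.

\begin{remark}
  The torus amplitudes do not extend to higher genus as invariants of
  $\Rep(G)$. The class
  \begin{align*}
    r=\sum_{i=0}^{p-1}\tau^i-\sum_C\Ind_C^GE+\Ind_1^GE
  \end{align*}
  has vanishing character by lemmas \ref{induced} and \ref{heis}. So
  every ring homomorphism $\Rep(G)\to\C$ sends it to zero. However, each
  term is a gerbe pushed forward along a finite covering. It therefore
  has an amplitude on any closed oriented surface in $BG$, namely the sum
  of the holonomies over all lifts. Take a surface of genus two, with
  standard generators $a_1,a_2$ sent to a basis of $G$ and $b_1,b_2$ sent
  to $0$. It has no lift to a non-trivial connected covering, and $\tau$
  has trivial holonomy on it. So the amplitudes of the terms add up to
  $p$.
\end{remark}

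\begin{remark}
  Modular invariance is an integrality phenomenon, and its failure after
  inverting $p$ is measured by negative K-theory. Let
  $\mc{T}\subset\mc{C}_G$ be the thick subcategory generated by the
  $\Ind_H^GE$. By \cite{MNN} it consists of the compact modules over the
  Borel $G$-spectrum of $E$. The geometric fixed points of this spectrum
  vanish at $G$, and at each $C$ they have homotopy ring
  $\Q_p(\mu_p)[u^{\pm1}]$ with trivial action of $G/C$. So the idempotent
  completion of $\mc{T}/\Perf(E[G])$ is the product of $p+1$ categories of
  perfect modules over a group ring of $G/C$ with these coefficients. Its
  Grothendieck group is free of rank $p(p+1)$, and a class in it is
  determined by the values $\chi(g,h)$ with $g\neq1$. By theorem
  \ref{main} the classes coming from $\mc{T}$ span a subgroup of rank at
  most $(p+1)+(p-1)=2p$. The localization sequence then shows that
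  \begin{align*}
    \dim_\Q K_{-1}(KU_p[G])\otimes\Q\geq p(p-1).
  \end{align*}
\end{remark}

\begin{thebibliography}{99}

\bibitem{At} M. F. Atiyah. Characters and cohomology of finite groups.
  \emph{Publ. Math. IH\'ES} 9, 1961.

\bibitem{AR} C. Ausoni and J. Rognes. Algebraic K-theory of topological
  K-theory. \emph{Acta Math.} 188, 2002.

\bibitem{BDRR} N. A. Baas, B. I. Dundas, B. Richter and J. Rognes. Stable
  bundles over rig categories. \emph{J. Topol.} 4, 2011.

\bibitem{BDR} N. A. Baas, B. I. Dundas and J. Rognes. Two-vector bundles
  and forms of elliptic cohomology. In \emph{Topology, geometry and
    quantum field theory}, LMS Lecture Note Ser. 308, 2004.

\bibitem{BCSY} T. Barthel, S. Carmeli, T. M. Schlank and L. Yanovski. The
  chromatic Fourier transform. \emph{Forum Math. Pi} 12, 2024.

\bibitem{Bar} B. Bartlett. On unitary 2-representations of finite groups
  and topological quantum field theory. arXiv:0901.3975.

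\bibitem{BMCSY} S. Ben-Moshe, S. Carmeli, T. M. Schlank and L. Yanovski.
  Descent and cyclotomic redshift for chromatically localized algebraic
  K-theory. arXiv:2309.07123.

\bibitem{BMS} S. Ben-Moshe and T. M. Schlank. Higher semiadditive
  algebraic K-theory and redshift. \emph{Compos. Math.} 160, 2024.

\bibitem{BN} D. Ben-Zvi and D. Nadler. Secondary traces. arXiv:1305.7177.

\bibitem{Bry} J.-L. Brylinski. \emph{Loop spaces, characteristic classes
    and geometric quantization}. Birkh\"auser, 1993.

\bibitem{BSY} R. Burklund, T. M. Schlank and A. Yuan. The chromatic
  Nullstellensatz. arXiv:2207.09929.

\bibitem{CP} J. A. Campbell and K. Ponto. Iterated traces in 2-categories
  and Lefschetz theorems. \emph{Algebr. Geom. Topol.} 22, 2022.

\bibitem{CCRY} S. Carmeli, B. Cnossen, M. Ramzi and L. Yanovski.
  Characters and transfer maps via categorified traces. arXiv:2210.17364.

\bibitem{CMNN} D. Clausen, A. Mathew, N. Naumann and J. Noel. Descent and
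  vanishing in chromatic algebraic K-theory via group actions on ring
  spectra. arXiv:2011.08233.

\bibitem{Dr} V. G. Drinfeld. Elliptic modules. \emph{Mat. Sb.} 94, 1974.

\bibitem{GK} N. Ganter and M. Kapranov. Representation and character
  theory in 2-categories. \emph{Adv. Math.} 217, 2008.

\bibitem{GM} J. P. C. Greenlees and J. P. May. Generalized Tate
  cohomology. \emph{Mem. Amer. Math. Soc.} 113, 1995.

\bibitem{HKR} M. J. Hopkins, N. J. Kuhn and D. C. Ravenel. Generalized
  group characters and complex oriented cohomology theories.
  \emph{J. Amer. Math. Soc.} 13, 2000.

\bibitem{HL} M. J. Hopkins and J. Lurie. Ambidexterity in $K(n)$-local
  stable homotopy theory. Preprint, 2013.

\bibitem{HSS} M. Hoyois, S. Scherotzke and N. Sibilla. Higher traces,
  noncommutative motives, and the categorified Chern character.
  \emph{Adv. Math.} 309, 2017.

\bibitem{Kr} T. Kragh. Orientations and connective structures on 2-vector
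  bundles. arXiv preprint, 2009.

\bibitem{Ku} N. J. Kuhn. Tate cohomology and periodic localization of
  polynomial functors. \emph{Invent. Math.} 157, 2004.

\bibitem{Lu} J. Lurie. Elliptic cohomology III: tempered cohomology.
  Preprint, 2019.

\bibitem{Mal} C. Malkiewich. Coassembly and the K-theory of finite
  groups. arXiv:1503.06504.

\bibitem{Mat} A. Mathew. The Galois group of a stable homotopy theory.
  \emph{Adv. Math.} 291, 2016.

\bibitem{MNN} A. Mathew, N. Naumann and J. Noel. Nilpotence and descent in
  equivariant stable homotopy theory. \emph{Adv. Math.} 305, 2017.

\bibitem{Str} M. Strauch. Geometrically connected components of
  Lubin--Tate deformation spaces with level structures. \emph{Pure Appl.
    Math. Q.} 4, 2008.

\bibitem{St} N. P. Strickland. $K(n)$-local duality for finite groups and
  groupoids. \emph{Topology} 39, 2000.

\bibitem{Tr} D. Treumann. Representations of finite groups on modules over
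  K-theory, with an appendix by A. Mathew. arXiv:1503.02477.

\bibitem{Yu} A. Yuan. Examples of chromatic redshift in algebraic
  K-theory. arXiv:2111.10837.

\end{thebibliography}

\end{document}
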